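# Cluster Expansion and Critical Exponents for One-Dimensional Long-Range Ising Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We iterate, one length scale at a time, a cluster expansion for the contours of the Ising chain with interaction $J(n)=n^{-\alpha}$, $n\ge2$, and a large nearest-neighbor coupling. For $\alpha$ slightly below $2$, the iteration at the critical temperature converges to a hyperbolic fixed point. As an application, we prove that the spontaneous magnetization and the susceptibility obey power laws with exponents $(2-\alpha)\nu/2$ and $(\alpha-1)\nu$, where $1/\nu=\sqrt{2(2-\alpha)}+O(2-\alpha)$. This establishes, for these chains, a prediction made by Kosterlitz in 1976.

## 1 Introduction

Cluster expansions describe a spin system in great detail, but usually only far from its critical point. For the Ising chain with interaction $n^{-\alpha}$, the phase transition was proved by Dyson [14] for $1<\alpha<2$ and by Fröhlich and Spencer [17] for $\alpha=2$. Imbrie [20] built a low-temperature expansion on the disconnected contours of [17]. Cassandro, Merola, Picco and Rozikov [13] treated a range of $\alpha<2$ with a large nearest-neighbor coupling. Recently, Affonso, Bissacot, Maia, Rodrigues and Welsch [1] obtained a convergent expansion in multiscale contours for all $\alpha>d\ge2$, and Bissacot and Corsini [9] did so for $1<\alpha\le2$ in one dimension.

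Much less is known near the critical point. When the transition is continuous, the spontaneous magnetization and the susceptibility are expected to satisfy
$$m(\beta)\asymp(\beta-\beta_c)^{\hat\beta},\qquad \chi(\beta)\asymp(\beta_c-\beta)^{-\gamma},$$
where $\asymp$ means that the ratio is bounded above and below by positive constants. There are three regimes. For $\alpha<3/2$, Aizenman and Fernández [5] proved the classical values $\hat\beta=1/2$ and $\gamma=1$. At $\alpha=2$ the magnetization jumps [3]. Bhattacharya [8] recently determined the size of this jump and studied the critical behavior of that chain. For $3/2<\alpha<2$ the transition is continuous [4], and the exponents should be non-classical and vary with $\alpha$.

In the last regime, Kosterlitz [22] extended the scaling theory of Anderson, Yuval and Hamann [6]. He predicted that the correlation length exponent behaves as $(2(2-\alpha))^{-1/2}$ when $\alpha\uparrow2$. See [7] for a recent field-theoretic treatment. Our main result, Theorem 3.4, proves the corresponding power laws. It concerns the interaction
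$$J(1)=J_1,\qquad J(n)=n^{-\alpha}\quad(n\ge2).\tag{1.1}$$

**Theorem.** *There is a function $\nu(\alpha)$, defined for $\alpha<2$ close to $2$, with*
$$\frac1{\nu(\alpha)}=\sqrt{2(2-\alpha)}+O(2-\alpha),$$
*and with the following property. For every large enough $J_1$ there is $\alpha_0<2$ such that, for all $\alpha\in(\alpha_0,2)$,*
$$m(\beta)\asymp(\beta-\beta_c)^{(2-\alpha)\nu/2}\quad\text{as }\beta\downarrow\beta_c,\qquad \chi(\beta)\asymp(\beta_c-\beta)^{-(\alpha-1)\nu}\quad\text{as }\beta\uparrow\beta_c .$$

The following consequence is immediate.

**Corollary 1.1.** *For these chains the exponents $\hat\beta$ and $\gamma$ exist and do not depend on $J_1$. They satisfy $2\hat\beta+\gamma=\nu$. With $\varepsilon=2-\alpha$,*
$$\hat\beta=\sqrt{\varepsilon/8}\,\big(1+O(\sqrt\varepsilon)\big),\qquad \gamma=(2\varepsilon)^{-1/2}\big(1+O(\sqrt\varepsilon)\big).$$

The general bounds on these exponents are $\hat\beta\le1/2$ and $\gamma\ge1$, see [2, 19]. Non-classical exponents were obtained for hierarchical models by Bleher and Sinai [10]. The closest translation invariant result is that of Slade [24], who determined $\gamma$ to first order for the weakly coupled $\varphi^4$ model with $\alpha$ slightly above $3/2$. Both works perturb a Gaussian measure. For Ising spins we know of no earlier proof that either exponent exists for any $\alpha\in(3/2,2)$, nor of their asymptotics. As in [13, 21], we need $J_1$ to be large. The case $J_1=1$ is not covered.

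Our expansion resembles that of [1], where contours with long-range interactions are rewritten as a hard-core polymer gas: smaller contours are summed into the weights, and the remaining interaction is removed by a Mayer expansion. In [1] this is done for all scales at once, which requires a Peierls bound. At the critical point there is no such bound, since contours are equally frequent at all scales. Their frequency is, however, of order $2-\alpha$. We therefore expand one scale at a time and follow the two quantities that do not contract, the strength of the interaction and the activity of a domain wall.

The approximate equations for these two quantities are those of [6, 22]. The use of a Banach space of activities, a finite-range decomposition and the extraction of local parts follows the method of Brydges and Yau [12], as developed in [11, 15, 24]. Off the critical point the iteration eventually leaves the region where it converges. We avoid this by raising or lowering the interaction at large scales and using the Griffiths inequalities.

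Section 2 constructs the expansion and proves that it converges at all scales for one value of $\beta$. Section 3 identifies this value with $\beta_c$ and derives the exponents.

## 2 Cluster Expansion

### 2.1 The Model and Contours

Spins $\sigma_i=\pm1$, $i\in\mathbb Z$, have Gibbs weight $\exp(\beta\sum_{i<j}J(j-i)\sigma_i\sigma_j+h\sum_i\sigma_i)$ and pressure $p(h)$. At $h=0$ we put
$$m(\beta)=\langle\sigma_0\rangle^+,\qquad \chi(\beta)=\sum_i\langle\sigma_0\sigma_i\rangle^+,\qquad \beta_c=\inf\{\beta:m(\beta)>0\}.$$
We use the following standard facts about summable ferromagnetic interactions, see [16, 19, 23].

* **(F1)** Correlations increase with nonnegative couplings and fields (Griffiths). The magnetization equals $p'(0+)$. It also equals the infimum, over $R$ and $h>0$, of $\langle\sigma_0\rangle^+$ in $[-R,R]$ with field $h$. If it vanishes, the Gibbs state is unique.
* **(F2)** $p(h)-p(0)\le\chi h^2/2$, by the GHS inequality [18].
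* **(F3)** Let $J=J^a+J^b$ with $J^a,J^b\ge0$, and let $B=2\beta\sum_{n\ge1}J^b(n)$. If the free state of $J^a$ has susceptibility $\chi^a<1/B$, then that of $J$ has susceptibility at most $\chi^a/(1-B\chi^a)$. This follows by integrating $\partial_t\chi\le B\chi^2$ along $J^a+tJ^b$, a consequence of Lebowitz's inequality.

Write $\varepsilon=2-\alpha$. Fix a smooth even function $\varrho\ge0$, supported in $[-\frac12,\frac12]$, such that $\psi=\varrho*\varrho$ satisfies $\int_0^1t\psi(t)\,dt=1$. Let $a_\varepsilon=\int_0^1t^{1-\varepsilon}\psi(t)\,dt$. For large integers $L$ and $N$, put $\tau=\log L$, $\ell_k=NL^k$, and
$$\Gamma(t)=\int_1^L\psi(t/r)\,r^{\varepsilon-3}dr,\qquad J^{(k)}(t)=a_\varepsilon^{-1}\ell_k^{\varepsilon-2}\,\Gamma(t/\ell_k).$$
For $n\ge1$ we have $\int_1^\infty\psi(n/r)r^{\varepsilon-3}dr=a_\varepsilon n^{-\alpha}$. Hence
$$J=J^<+\sum_{k\ge0}J^{(k)},\qquad J^<(n)=(J_1-1)\mathbb 1_{n=1}+a_\varepsilon^{-1}\int_1^N\psi(n/r)\,r^{\varepsilon-3}dr .$$
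The interaction $J^<$ vanishes for $n\ge N$.

For $g=e^x$ let $G=\frac g2\Gamma$. Given a real white noise $\mathcal N$ on $\mathbb R^2$, the field
$$\zeta(t)=(g/2)^{1/2}\int_1^L\!\!\int_{\mathbb R}r^{\varepsilon/2-2}\varrho\big((t-t')/r\big)\,\mathcal N(dt'\,dr)$$
satisfies $\mathbb E\zeta(t)\zeta(t')=G(t-t')$. Its restrictions to sets at distance at least $L$ are independent. We allow complex $\varepsilon$ and $x$ of modulus at most $1/2$.

A *polymer* is an interval with integer endpoints and positive length. A *block* is a polymer of length one. For a finite union of blocks $Y$, let $\|h\|_Y^2=\int_Y(|h|^2+|\dot h|^2)$ be the complex $H^1$ norm. Until the end of Proposition 2.8, constants $C$ are independent of $L$ and of the parameter $A$ below.

**Lemma 2.1.** *There is $\kappa\in(0,\frac12)$ such that, for every $L\le\infty$, every $Y$ and every function $|s|\le1$,*
$$\mathbb E\,e^{3\kappa\|\zeta\|_Y^2}\le C^{|Y|},\qquad\|G*s\|_Y^2\le C|Y| .$$

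*Proof.* By Plancherel's theorem and $\int_1^\infty r^{-3/2}dr<\infty$, the linear map $\mathcal N\mapsto(\zeta,\dot\zeta)\in L^2(\mathbb R)^2$ is bounded uniformly in $L$. So $\|\zeta\|_Y^2$ is a nonnegative quadratic form in $\mathcal N$ with bounded norm, and its trace is at most $C|Y|$. Diagonalizing it gives the first bound. The second follows from $\int(|G|+|\dot G|)\le C$. ∎

**Definition 2.2.** An *activity* is a sequence $K=(K_n)_{n\ge1}$ of entire functions from $H^1([0,n])$ to $2\times2$ matrices indexed by signs, such that $K_n(-h)_{\eta\eta'}=K_n(h)_{-\eta,-\eta'}$. Translation defines $K(Y;h)$ for every polymer $Y$. Let $|\cdot|$ be the maximal row sum. For a large parameter $A$, the activities with
$$\|K\|=\sup_{n,h}A^n|K_n(h)|\,e^{-\kappa\|h\|^2_{[0,n]}}<\infty$$
form a Banach space $\mathcal B$.

Let $\Sigma=\operatorname{diag}(1,-1)$. Two activities, both zero for $n\ge2$, play a special role:
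$$I_1(h)=e^{\Sigma\int_0^1h},\qquad W_1(h)_{\eta\eta'}=\mathbb 1_{\eta\ne\eta'}\int_0^1e^{\eta\int_0^th-\eta\int_t^1h}\,dt .$$
The first describes a block in a pure phase, and the second a block with one wall. We put $y(K)=K_1(0)_{+-}$, so that $y(W)=1$.

**Definition 2.3.** A *configuration* in a polymer $X$ consists of polymers $Y_1,\dots,Y_q\subset X$, $q\ge0$, ordered from left to right with disjoint interiors, together with signs $s_0,\dots,s_q$. The closed interval between $Y_r$ and $Y_{r+1}$, possibly a point, is a *gap* and carries the sign $s_r$. The two outer gaps are unbounded and carry $s_0$ and $s_q$. The *profile* $s(t)$ equals the sign on the gaps and $0$ on the polymers. A *contour* is a configuration with $q\ge1$ whose bounded gaps are all shorter than $L$.

The partition function of the polymer gas with activity $K$ is the matrix
$$F(X;h)_{\eta\eta'}=\sum e^{\int_Xsh}\prod_{r=1}^qK(Y_r;h)_{s_{r-1}s_r},\tag{2.1}$$
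where the sum is over configurations in $X$ with $s_0=\eta$ and $s_q=\eta'$.

Conversely, every translation invariant family $F$ of this kind determines an activity. Put
$$\widehat F(X)=\sum_P(-1)^{|P|}F(X_0)\cdots F(X_{|P|}),\tag{2.2}$$
where $P$ runs over sets of interior integer points of $X$, and $X_0,\dots,X_{|P|}$ are the resulting pieces. With concatenation as the product, this reads $\widehat F=F(1+F)^{-1}$, that is, $F=\sum_{r\ge1}\widehat F^{\,r}$. So (2.1) holds exactly when $\widehat F=I+K$.

### 2.2 Hamiltonian via Contours

To add one scale of the interaction, we give a configuration the energy and the weight
$$H(s)=\frac12\iint G(t-t')\big(1-s(t)s(t')\big)\,dt\,dt',$$
$$\mathcal W=e^{\int_Xsh-H(s)}\;\mathbb E\prod_{r=1}^qK(Y_r;h+G*s+\zeta)_{s_{r-1}s_r}.$$
Let $F^\sharp(X;h)_{\eta\eta'}$ be the sum of $\mathcal W$ over the configurations in (2.1).

**Lemma 2.4.**

*(a) Let $\varepsilon,x$ be real and $|X|\ge L$. Let $X^-,X^+$ be the half-lines to the left and right of $X$, and put $b=G*(\eta\mathbb 1_{X^-}+\eta'\mathbb 1_{X^+})$. Then*
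$$F^\sharp(X;h)_{\eta\eta'}=Z_X^{-1}\,\mathbb EF(X;h+b+\zeta)_{\eta\eta'},$$
*where $\log Z_X=|X|\int G-\frac12\iint_{X^2}G$ is affine in $|X|$.*

*(b) Cut $X$ at a point of a gap of length at least $L$, possibly an unbounded one. Then $\mathcal W$ is the product of the weights of the two resulting configurations.*

*Proof.* (a) Apply the Gaussian shift formula
$$\mathbb E\big[e^{\int v\zeta}\Phi(\zeta)\big]=e^{\frac12\iint vGv}\,\mathbb E\,\Phi(\zeta+G*v)$$
to each term of (2.1), with $v=s\mathbb 1_X$. Note that $b+G*v=G*s$. Since $X^-$ and $X^+$ do not interact, $\int_Xsb+\frac12\iint vGv=\log Z_X-H(s)$.

(b) A pair $t,t'$ contributes to $H$ only if $|t-t'|<L$ and the interval between them meets a polymer. Such an interval cannot meet polymers on both sides of the gap, so $H$ is additive. On the polymers of one side, $G*s$ does not depend on the polymers of the other side. Finally, the values of $\zeta$ on the two groups of polymers are independent. ∎

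### 2.3 Partition Function of a Polymer Gas

For $\varphi\in H^1([0,n])$ put $h(t)=L^{-1}\varphi(t/L)$. Then
$$\|h\|^2_{[0,nL]}\le L^{-1}\|\varphi\|^2,\qquad\int_0^{nL}|\dot h|^2\le L^{-3}\|\varphi\|^2 .\tag{2.3}$$
Define $F^*([0,n];\varphi)=F^\sharp([0,nL];h)$ and $K^*=\widehat{F^*}-I$. The next lemma is our Mayer expansion.

**Lemma 2.5.** *We have*
$$K_n^*(\varphi)=\sum_{\text{contours}}\ \sum_P(-1)^{|P|}\,\mathcal W_P .$$
*The first sum is over contours in $[0,nL]$ whose polymers meet both $(0,L)$ and $((n-1)L,nL)$. The second is over sets $P\subset\{L,\dots,(n-1)L\}$ that avoid the interiors of the polymers. Here $\mathcal W_P$ is the product of the weights of the pieces cut out by $P$.*

*Proof.* Expanding (2.2) gives the same sum over all configurations. Suppose that one of $L,\dots,(n-1)L$ lies in a gap of length at least $L$. By Lemma 2.4(b), adding this point to $P$ changes only the sign of the term, so the configuration contributes zero. The remaining configurations are the stated contours and, for $n=1$, the empty one, which gives $I_1$. ∎

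We now normalize. Writing $a$ for a constant field, set
$$d_1=K_1^*(0)_{++},\qquad d_2=K_2^*(0)_{++},\qquad\log z=\partial_a\big(e^{-a}K^*_1(a)_{++}\big)\big|_{a=0}.$$
One *step* of the expansion is the map $(x,K)\mapsto(x',K')$ defined by
$$F'([0,n];\varphi)=e^{d_2-n(d_1+d_2)}F^*([0,n];\varphi/z),\qquad K'=\widehat{F'}-I,\qquad x'=x+\tau\varepsilon+2\log z.\tag{2.4}$$

For the Ising chain we start from $g_0=2\beta N^\varepsilon/a_\varepsilon$ and
$$F_0([0,n];h)_{\eta\eta'}=\sum_\sigma\exp\Big(\beta\sum_{i<j}J^<(j-i)(\sigma_i\sigma_j-1)+\frac1N\sum_{0<i\le nN}\sigma_ih(i/N)\Big).\tag{2.5}$$
The sum is over $\sigma$ with $\sigma_i=\eta$ for $i\le0$ and $\sigma_i=\eta'$ for $i\ge nN$. We write $K^{(k)}$, $F_k$, $g_k$, $z_k$ for the iterates, and put $m_k=z_0\cdots z_{k-1}$. By (2.4),
$$g_k=2\beta a_\varepsilon^{-1}\ell_k^{\varepsilon}m_k^2 .\tag{2.6}$$
In Section 3 we also consider *modified* iterations. There, step $k$ is performed with another value $\bar g_k$ in place of $g_k$, and $g_k$ is still defined by (2.6). In the unmodified iteration $\bar g_k=g_k$.

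**Proposition 2.6.** *Let the parameters be real. As long as the iteration is defined, $F_k([0,n];h)_{\eta\eta'}$ equals a positive constant times the partition function of the Ising chain on $\{1,\dots,n\ell_k\}$, with last spin $\eta'$, with interaction*
$$J^<+\sum_{j<k}(\bar g_j/g_j)\,J^{(j)},$$
*and with field*
$$\frac{h(i/\ell_k)}{m_k\ell_k}+\eta b_i^-+\eta'b_i^+ .$$
*The logarithm of the constant is affine in $n$ and independent of $h,\eta,\eta'$. The fields $b^\pm\ge0$ vanish at distance more than $\ell_k$ from the corresponding end. If $\bar g_j\le g_j$ for all $j<k$, then at distance $D\ge N$ from that end they are at most $CD^{1-\alpha}\max_{j<k}m_j$.*

*Proof.* For $k=0$ this is (2.5). In step $k$, Lemma 2.4(a) replaces $h$ by $h+b+\zeta$. Integrating over $\zeta$ gives a constant and adds the pair coupling
$$\frac{G(t/\ell_k)}{(m_k\ell_k)^2}=\frac{\bar g_k}{g_k}\,\beta J^{(k)}(t).$$
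The term $b$ adds to $b_i^\pm$ the integral of $m_k(\bar g_k/g_k)\beta J^{(k)}(i-t)$ over the corresponding exterior half-line. The rescaling replaces $m_k\ell_k$ by $m_{k+1}\ell_{k+1}$. ∎

### 2.4 Activity Bounds

**Proposition 2.7.** *For $L\ge12$ and $A$ large, the step is a holomorphic map of $(\varepsilon,x,K)$ near the origin of $\mathbb C^2\times\mathcal B$, and $K'=0$ when $K=0$.*

*Proof.* Consider a contour in Lemma 2.5 with $q$ polymers of total length $j$. Its gaps are shorter than $L$, so $n\le q+1+j/L$. The energies of its pieces have total modulus at most $Cj+C_Lq$. Also $|e^{\int sh}|\le C^ne^{\kappa\|\varphi\|^2/4}$. By Lemma 2.1 and (2.3),
$$|\mathcal W_P|\le C^{n+j}C_L^q\,A^{-j}\|K\|^q\,e^{\kappa\|\varphi\|^2/2}.\tag{2.7}$$
Given the lengths of the polymers, there are at most $2(2L)^q$ choices of positions and signs, and at most $2^n$ choices of $P$. Therefore
$$(2A)^n|K_n^*(\varphi)|\,e^{-\kappa\|\varphi\|^2/2}\le CA\sum_{q\ge1}\Big(C_LA\|K\|\sum_{j\ge1}\big(CA^{1/L-1}\big)^j\Big)^q .$$
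This converges when $A$ is large and $\|K\|$ is small.

Put $c=e^{d_2}$. From $\widehat F=F(1+F)^{-1}$ we get
$$\widehat{F'}([0,n];\varphi)=e^{-n(d_1+d_2)}\,c\sum_{r\ge0}(1-c)^r\,\big(\widehat{F^*}\big)^{r+1}([0,n];\varphi/z).\tag{2.8}$$
For small $K$ we have $|z|^2\ge\frac12$ and $|e^{-d_1-d_2}|\le\frac32$. The preceding bound gives
$$\sum_n(3A/2)^n\sup_\varphi\big|\widehat{F^*}([0,n];\varphi/z)\big|\,e^{-\kappa\|\varphi\|^2}\le CA .$$
Since $|1-c|=O(\|K\|)$, the series (2.8) converges in $\mathcal B$. The map is thus locally bounded, and it is holomorphic after evaluation at any $n$ and $\varphi$. Hence it is holomorphic. ∎

Let $D$ be the derivative of $K\mapsto K'$ at $K=0$. It maps diagonal activities to diagonal ones, and off-diagonal activities to off-diagonal ones.

**Proposition 2.8.**

*(a) $DW=\omega W$, where $\omega=L\exp\big(-g(L^\varepsilon-1)/\varepsilon\big)$.*

*(b) If $L$ is large and then $A$ is large, at $\varepsilon=x=0$ we have $\|DK-y(DK)W\|\le\frac14\|K\|$.*

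*Proof.* The linear part $K^{\rm lin}$ of $K^*$ is the sum over the contours with $q=1$, and for these $P=\emptyset$.

(a) The activity $W$ is an average of $e^{\int s_th}$ over step functions $s_t$ with one wall at $t$. The Gaussian integration multiplies each term by $e^{-H(s_t)}$, and
$$H(s_t)=g\int_0^\infty r\,\Gamma(r)\,dr=g\,\frac{L^\varepsilon-1}{\varepsilon}.$$
Summing over the $L$ blocks gives $K^{\rm lin}=\omega W$. The normalization (2.4) does not see off-diagonal entries at this order.

(b) Linearizing (2.8) gives $DK-y(DK)W=\Pi K^{\rm lin}$. Here $\Pi$ subtracts
$$\Big(d_1+\Sigma\log z\int\varphi\Big)e^{\Sigma\int\varphi}+yW_1\quad\text{for }n=1,\qquad d_2\,e^{\Sigma\int\varphi}\quad\text{for }n=2,\tag{2.9}$$
with the coefficients computed from its argument. The operator $\Pi$ is bounded uniformly in $L$ and $A$, and it annihilates the functions (2.9). It therefore suffices to show that $K^{\rm lin}$ is close to functions of that form. Assume $\|K\|=1$.

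First consider polymers with $|Y|>n$. Since $n\le2+|Y|/L$, they satisfy $n\le2|Y|/3$. By (2.7), they contribute at most $L\sum_{j\ge2}(CA^{-1/3})^j\le CLA^{-2/3}$ to the norm.

The remaining polymers are the $L$ blocks for $n=1$, and $Y=[L-1,L+1]$ for $n=2$. Let $\bar s$ equal $\eta$ to the left of $Y$ and $\eta'$ elsewhere. Write $\mathcal W=e^{\int_X\bar sh}Q(h|_Y)$. For fixed signs, the function $Q$ is the same for all the blocks. Since $H(s)=\mathbb 1_{\eta\ne\eta'}\log L+O(1)$, Lemma 2.1 gives
$$|Q(h)|\le CA^{-n}L^{-\mathbb 1_{\eta\ne\eta'}}\,e^{4\kappa\|h\|_Y^2}.$$
Apply Cauchy's formula to $t\mapsto Q(th)$ on the circle $|t|=1+1/\|h\|_Y$. It shows that $Q(h)-Q(0)$ and $Q(h)-Q(0)-Q'(0)h$ obey the same bound, with $8\kappa$ in place of $4\kappa$ and an extra factor $\|h\|_Y$ or $\|h\|_Y^2$ respectively. There are three cases, and in each the error is measured in $\mathcal B$.

* If $n=2$, an off-diagonal entry is $O(L^{-1})$. By (2.3), a diagonal entry is $Q(0)e^{\eta\int\varphi}+O(L^{-1/2})$.

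* Let $n=1$ and $\eta=\eta'$. On each block $Y$, Poincaré's inequality gives $Q'(0)h=(Q'(0)1)\int_Yh+O(A^{-1}\|\dot h\|_{L^2(Y)})$. By (2.3), $\sum_Y\|\dot h\|_{L^2(Y)}\le L^{-1}\|\varphi\|$ and $\sum_Y\|h\|_Y^2\le L^{-1}\|\varphi\|^2$. So the sum over blocks is $e^{\eta\int\varphi}\big(LQ(0)+(Q'(0)1)\int\varphi\big)+O(L^{-1})$.

* Let $n=1$ and $\eta\neq\eta'$. Since $\sum_Y\|h\|_Y\le\|\varphi\|$, replacing $Q(h)$ by $Q(0)$ costs $O(L^{-1})$. What remains is a Riemann sum, equal to $LQ(0)W+O(L^{-1})$.

By the spin-flip symmetry, the main terms have the form (2.9). Thus $\|\Pi K^{\rm lin}\|\le CL^{-1/2}+CLA^{-2/3}$. ∎

From now on $L$ and $A$ are fixed. Write
$$K=E+y(W+T),$$
where $E$ is diagonal, $T$ is off-diagonal and $y(T)=0$. Conjugation by $\Sigma$ changes the sign of the off-diagonal entries and commutes with the step. Hence $z$ and $E'$ are even in $y$, and the off-diagonal part of $K'$ is odd in $y$. It follows that the step is holomorphic, near the origin, in the variables $\varepsilon$, $x$, $w=y^2$ and $U=(E,T)$.

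By Proposition 2.8(a), on $\{w=0,U=0\}$ we have $U'=0$, $z=1$ and $y'/y=\omega$. Let $\mathcal L$ be the derivative of $U'$ with respect to $U$ at the origin. It is block triangular, and its diagonal blocks have norm at most $1/4$. We pass to an equivalent norm in which $\|\mathcal L\|\le1/2$. The linear parts of $U'$ and $2\log z$ have the form $\mathcal LU+wU_1$ and $\Theta(U)+c_1w$. Set
$$S=U-w(1-\mathcal L)^{-1}U_1,\qquad\xi=x+\Theta\big((1-\mathcal L)^{-1}S\big).$$

**Proposition 2.9.** *After multiplying $w$ by a positive constant, the step takes the form*
$$\begin{aligned}
\xi'&=\xi+\tau(\varepsilon-w)+O\big((|w|+\|S\|)r\big),\\
\log(w'/w)&=-2\tau\xi+O\big(|\xi|^2+|\varepsilon|+|w|+\|S\|\big),\\
S'&=\mathcal LS+O\big((|w|+\|S\|)r\big),\\
2\log z&=-\tau w+\Theta(S)+O\big((|w|+\|S\|)r\big),
\end{aligned}\tag{2.10}$$
*where $r=|\xi|+|w|+\|S\|+|\varepsilon|$ and the error terms are holomorphic.*

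*Proof.* We have $\log\omega=-\tau x+O(|x|^2+|\varepsilon|)$. Taylor's formula then gives (2.10) with $c_*w$ in place of $w$ in the first and last lines, where $\tau c_*=-c_1-\Theta((1-\mathcal L)^{-1}U_1)$. It remains to prove that $c_*>0$.

Take $\varepsilon=x=0$ and $K=yW$. For fixed $k$, expand in powers of $y$. The equations just obtained show that the coefficient of $y^2$ in $U_k$ is bounded uniformly in $k$. They also show that the coefficient of $y^2$ in $x_k=2\log m_k$ is $-\tau c_*k+O(1)$. Consequently the coefficient of $y^2$ in
$$M_k:=m_k\,\partial_a\log F_k([0,1];a)_{++}\big|_{a=0}$$
is $-\tau c_*k/2+O(1)$.

We compute this coefficient in a second way. The initial gas consists of step functions with at most one wall per block, each wall having weight $y\,dt$. Put $\ell=L^k$. By the proof of Proposition 2.6, $M_k$ is the mean magnetization of this gas in $[0,\ell]$ with pair interaction
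$$G_k(t)=\frac12\int_1^\ell\psi(t/r)\,r^{-3}dr\le\frac12\min(t^{-2},C)$$
and boundary field $G_k*\mathbb 1_{[0,\ell]^c}+O(y^2)$. Thus
$$M_k=1-\frac{2y^2}{\ell}\iint(t'-t)\,e^{-H_k(t'-t)}\,dt\,dt'+O(y^4).$$
The integral is over $0<t<t'<\ell$ in different blocks, and
$$H_k(r)=4\int_0^\infty\min(t,r)\,G_k(t)\,dt\le2\log r+C\qquad(r\ge1).$$
The integral is therefore at least $c\,\ell\log\ell$ for large $k$. Comparing the two computations as $k\to\infty$ gives $c_*>0$. ∎

We now place the Ising chain in these coordinates. Let $y_0=e^{-2\beta(J_1-1)}$.

**Lemma 2.10.** *Let $N$ be large and then $J_1$ large. The initial data are holomorphic in $(\varepsilon,\beta)$ for $|\varepsilon|$ small and $|\beta-\frac12|\le\frac1{10}$. They satisfy $\|U_0\|\le C/N$ and $|w_0|\asymp|y_0|^2$. Only the constants in the last relation depend on $N$.*

*Proof.* Walls at distance at least $N$ do not interact in (2.5). By the cancellation in Lemma 2.5, for $n\ge2$ the sum $\widehat{F_0}([0,n])$ contains only configurations with a wall in every block. Each wall has weight at most $C_N|y_0|$. Hence the expansion of $K^{(0)}$ in powers of $y_0$ converges in $\mathcal B$.

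For the terms with at most one wall, compare the sum in (2.5) with an integral. The term without walls is $O(1/N)$. The term with one wall is
$$Ne^{-2\beta\sum_{n\ge1}nJ^<(n)}\big(W+O(1/N)\big).$$
The remaining terms are $O_N(y_0^2)$ on the diagonal and $O_N(y_0^3)$ off the diagonal. ∎

### 2.5 Convergence of the Cluster Expansion

Up to error terms, (2.10) is a discretization of the flow $\dot\xi=\varepsilon-w$, $\dot w=-2\xi w$. This flow has a saddle at $\xi=0$, $w=\varepsilon$, with eigenvalues $\pm\mu$, where $\mu=\sqrt{2\varepsilon}$. Its stable curve is $\xi=f(w)$, where
$$f(w)=\operatorname{sgn}(w-\varepsilon)\big(w-\varepsilon-\varepsilon\log(w/\varepsilon)\big)^{1/2}.$$
Put
$$\lambda(w)=2w\frac{df}{dw}=\frac{w-\varepsilon}{f(w)},\qquad u=\xi-f(w).$$
Then $\lambda(\varepsilon)=\mu$, and $\sqrt w\le\lambda(w)\le C\sqrt w$ for $w\ge\varepsilon/2$. The lower bound follows from $\log t\ge1-1/t$. By scaling, $f$ is holomorphic and $O(\sqrt w)$ on a disc of radius $cw$ around each $w\ge\varepsilon/2$.

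For small $w\ge\varepsilon/2$, $|u|\le\sqrt w$ and $\|S\|\le w$, the equations (2.10) become
$$\begin{aligned}
u'&=(1+\tau\lambda(w))\,u+O(w^{3/2}),\\
w'&=w-2\tau w\,(f(w)+u)+O(w^2),\\
S'&=\mathcal LS+O(w^{3/2}).
\end{aligned}\tag{2.11}$$
These estimates hold on complex neighborhoods of radii $c\sqrt w$, $cw$, $cw$ in $u$, $w$, $S$. By Cauchy's inequality, tangent vectors evolve according to
$$\begin{aligned}
\delta u'&=(1+\tau\lambda)\,\delta u+O\big(w|\delta u|+(\sqrt w+|u|/\sqrt w)|\delta w|+\sqrt w\,\|\delta S\|\big),\\
\delta w'&=(1-2\tau f-\tau\lambda-2\tau u)\,\delta w-2\tau w\,\delta u+O\big(w^{3/2}|\delta u|+w|\delta w|+w\|\delta S\|\big),\\
\delta S'&=\mathcal L\,\delta S+O\big(w|\delta u|+\sqrt w\,|\delta w|+\sqrt w\,\|\delta S\|\big).
\end{aligned}\tag{2.12}$$
Define the tube and the cone
$$\mathcal T=\{\varepsilon-M_1\varepsilon^{3/2}\le w\le w_*,\ |u|\le Mw,\ \|S\|\le w\},$$
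$$\mathcal C=\{\delta u>0,\ |\delta w|\le2\sqrt w\,\delta u,\ \|\delta S\|\le\sqrt w\,\delta u\}.$$
We choose, in this order, $M$ large, $M_1\ge M$ large, and $w_*$ small. None of them depends on $\varepsilon$ or $J_1$.

**Lemma 2.11.** *For small $\varepsilon>0$ the following hold on $\mathcal T$.*

*(a) The image of a point satisfies $|u'|\le2Mw'$ and the two other conditions defining $\mathcal T$. After a number of steps in $\mathcal T$ that depends only on $\varepsilon$, an orbit satisfies $|w-\varepsilon|\le M_1\varepsilon^{3/2}$ and $\|S\|\le C\varepsilon^{3/2}$ for as long as it stays in $\mathcal T$.*

*(b) If $|u|\ge Mw/2$, then $u'$ has the sign of $u$, and $|u'|/w'\ge(1+c\sqrt w)\,|u|/w$.*

*(c) The cone $\mathcal C$ is invariant, and in it $\delta u'=(1+\tau\lambda(w)+O(w))\,\delta u$.*

*Proof.* (a) By (2.11),
$$w'-\varepsilon=(1-2\tau w/\lambda)(w-\varepsilon)+O(Mw^2),\qquad w/\lambda\asymp\sqrt w .$$
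So the band $|w-\varepsilon|\le M_1\varepsilon^{3/2}$ is invariant. Above the band, $|w-\varepsilon|$ contracts by a factor at most $1-c\sqrt\varepsilon$, and the band cannot be overshot. The other claims follow from $\|S'\|\le\frac12\|S\|+Cw^{3/2}$ and the first line of (2.11).

(b) For large $M$ we have $|u'|\ge(1+\frac\tau2\sqrt w)|u|$. Also $f\ge-O(w)$ on $\mathcal T$, so $w'\le w(1+O(w))$.

(c) The formula for $\delta u'$ and the bound on $\delta S'$ follow directly from (2.12). Moreover,
$$|\delta w'|\le2\sqrt w\,\delta u\,\big(1-2\tau f-\tau\lambda+\tau\sqrt w+O(w)\big),$$
$$2\sqrt{w'}\,\delta u'=2\sqrt w\,\delta u\,\big(1-\tau f+\tau\lambda+O(w)\big).$$
The second quantity is the larger one, because $\lambda\ge\sqrt w$ and $f\ge-O(w)$. ∎

Let $P_k(\beta)=(u_k,w_k,S_k)$ denote the orbit of the Ising chain. We say that a compact interval of values of $\beta$ *crosses* the tube at step $k$ if, on that interval, $P_k\in\mathcal T$, $\partial_\beta P_k\in\mathcal C$, and $u_k/w_k$ goes from $-M$ to $M$.

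**Lemma 2.12.** *For $J_1$ large and then $\varepsilon$ small, some interval crosses the tube at some step $k_0$.*

*Proof.* Finitely many steps, and their derivatives in $\beta$, depend continuously on $\varepsilon$. So it suffices to obtain strict inequalities at $\varepsilon=0$, where $f(w)=\sqrt w$.

Put $k_0=\lceil30J_1\rceil$ and $\theta=3/4$. Fix $\rho$ small and then $N$ large, and let $\beta$ be complex with $|\beta-\frac12|\le\rho$. By Lemma 2.10, $e^{-3J_1}\le|w_0|\le e^{-3J_1/2}$ for large $J_1$. Induction in (2.10) gives, for $k\le k_0$,
$$|w_k|\le e^{-J_1},\qquad\|S_k\|\le C(\theta^k/N+e^{-J_1}),\qquad|\xi_k-\log2\beta|\le C/N .$$
Indeed, each step multiplies $|w|$ by at most $e^{C(\rho+1/N)}$. Hence $\xi_{k_0}$ has a real zero $\beta_0$ with $|\beta_0-\frac12|\le\rho/4$. By Cauchy's inequality, $\partial_\beta\xi_{k_0}\in[1,3]$ for real $\beta$ with $|\beta-\frac12|\le\rho/2$.

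Let $\bar w=w_0(\beta_0)$, and restrict to the disc $|\beta-\beta_0|\le\bar w^{1/4}$. Summing the first line of (2.10) backwards from $k_0$ gives $|\xi_k|\le C(\theta^k+\bar w^{1/4})$. Therefore $\sum_{k\le k_0}(|\xi_k|+|w_k|+\|S_k\|)\le C$, and so $|w_k|\asymp\bar w$. The third line of (2.10) now gives
$$\|S_{k_0}\|\le C\big(k_0\theta^{k_0}+\bar w^{5/4}\big)\le C\bar w^{5/4}.$$
On the disc of half the radius, Cauchy's inequality yields $|\partial_\beta w_{k_0}|\le C\bar w^{3/4}$ and $\|\partial_\beta S_{k_0}\|\le C\bar w$. On its real diameter we get $\partial_\beta u_{k_0}\ge\frac12$, and the conditions on $w$, $S$ and the cone hold strictly. Since $u_{k_0}(\beta_0)=O(\bar w^{1/2})$, the ratio $u_{k_0}/w_{k_0}$ passes from below $-M$ to above $M$. ∎

Constants in relations $\asymp$ may from now on depend on $\varepsilon$ and $J_1$.

**Theorem 2.13.** *There are nested intervals $\mathcal I_k=[\beta_k^-,\beta_k^+]$, $k\ge k_0$, such that $\mathcal I_k$ crosses the tube at step $k$. They shrink to a point $\beta_*$, and $P_k(\beta_*)$ converges geometrically to a fixed point. There is a number $\Lambda=1+\tau\mu+O(\varepsilon)$, independent of $J_1$, such that*
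$$|\beta_k^\pm-\beta_*|\asymp\Lambda^{-k}.$$

*Proof.* Suppose that $\mathcal I_k$ crosses the tube at step $k$. By Lemma 2.11(a) and (c), $u_{k+1}/w_{k+1}$ is strictly increasing on $\mathcal I_k$. By (b), it is below $-M$ at the left endpoint and above $M$ at the right one. This defines $\mathcal I_{k+1}$. Since $\partial_\beta u_k$ grows geometrically, the intervals shrink to a point $\beta_*$. By (b) again,
$$|u_k(\beta_*)|\le Mw_k(\beta_*)/2\qquad\text{for all }k\ge k_0.\tag{2.13}$$

At late times the orbit lies in the convex set
$$\mathcal V=\{|u|\le2M\varepsilon,\ |w-\varepsilon|\le M_1\varepsilon^{3/2},\ \|S\|\le\varepsilon/2\}.$$
On $\mathcal V$, use the coordinates
$$u,\qquad v=\frac{w-\varepsilon}{\sqrt\varepsilon}+\frac u{\sqrt2},\qquad\varepsilon^{-1/4}S,$$
with the maximum norm. By (2.12), the derivative of the step is
$$\operatorname{diag}\big(1+\tau\mu,\ 1-\tau\mu,\ \mathcal L+O(\sqrt\varepsilon)\big)+O(\varepsilon^{3/4}).\tag{2.14}$$

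Consider the difference of two orbits that stay in $\mathcal V$ forever. If its first coordinate were nonzero and largest in modulus at some time, (2.14) shows that it would remain so and grow without bound. Hence one of the other two coordinates always dominates, and the difference contracts by a factor $1-\tau\mu/2$ at each step. Applied to $P_k(\beta_*)$ and its shift, this gives geometric convergence to a fixed point $P_*$. Applied to constant orbits, it shows that $P_*$ is the only fixed point in $\mathcal V$. In particular $P_*$ does not depend on $J_1$.

The error in (2.14) is smaller than the spectral gap by a factor $O(\varepsilon^{1/4})$. So the derivative at $P_*$ has a simple real eigenvalue $\Lambda$ near $1+\tau\mu$, with left eigenvector $\pi=\delta u+O(\varepsilon^{1/4})$. On the cone, $\pi$ is comparable to $\delta u$ and to the norm.

Let $\beta\in\mathcal I_k$ and $k_0\le j\le k$. Integrating Lemma 2.11(c) between $\beta_*$ and $\beta$ shows that $P_j(\beta)-P_j(\beta_*)=O(\vartheta^{k-j})$ for some $\vartheta=\vartheta(\varepsilon)<1$. Increasing $\vartheta$ if necessary, we get $P_j(\beta)-P_*=O(\vartheta^j+\vartheta^{k-j})$. For large $j$ it follows that
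$$\pi(\partial_\beta P_{j+1})=\big(\Lambda+O(\vartheta^j+\vartheta^{k-j})\big)\,\pi(\partial_\beta P_j).$$
These factors are also bounded above and below by positive constants. Hence $\partial_\beta u_k\asymp\Lambda^k$, uniformly on $\mathcal I_k$.

Together with (2.13) and $u_k(\beta_k^\pm)=\pm Mw_k(\beta_k^\pm)$, this gives the estimate for $|\beta_k^\pm-\beta_*|$. Finally, $\lambda(w)=\mu+O(\varepsilon)$ on $\mathcal V$, so Lemma 2.11(c) gives $\Lambda=1+\tau\mu+O(\varepsilon)$. ∎

We define $\nu$ by $\Lambda=L^{1/\nu}$. Then $1/\nu=\sqrt{2\varepsilon}+O(\varepsilon)$.

## 3 Critical Exponents

For a real activity and a constant field $a$, let
$$\varpi(a)=\limsup_{n\to\infty}\frac1n\log|F([0,n];a)| .$$
Let $p_k$ be the pressure of the finite-range chain in Proposition 2.6, and put $h_k=(m_k\ell_k)^{-1}$. For $K=K^{(k)}$, all four entries of $F_k$ have the same growth rate, and
$$\varpi(a)=\ell_k\,p_k(ah_k)+\text{const}.\tag{3.1}$$

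**Lemma 3.1.**

*(a) If $\|K\|$ is small, then $\varpi(a)=a+O(\|K\|^{1/2})$ for $a\in[0,1]$.*

*(b) If $\varepsilon/2\le w\le3\varepsilon$ and $\|S\|\le\varepsilon$, then $\varpi''(0)\le C\varepsilon^{-1/2}$.*

*Proof.* Since $F=\sum_{r\ge1}\widehat F^{\,r}$, the number $e^{-\varpi(a)}$ is the smallest modulus of a zero of
$$\Delta(t)=\det\Big(1-\sum_{n\ge1}t^n\,\widehat F([0,n];a)\Big).$$
For $|t|\le3$ we have $\Delta(t)=(1-te^a)(1-te^{-a})+O(\|K\|)$. By Rouché's theorem there are exactly two zeros in this disc, and (a) follows.

In (b) we may take $y>0$. Then $c\sqrt\varepsilon\le y\le C\sqrt\varepsilon$ and $\|U\|\le C\varepsilon$. For complex $|a|\le\delta y$ and $|t-1|\le3y$,
$$\Delta(t)=\big(1-t(1+y)\big)\big(1-t(1-y)\big)+O\big(y(\delta y+\varepsilon)\big).$$
For a small constant $\delta$, there is exactly one zero within $y/2$ of each of the points $(1\pm y)^{-1}$. Hence $\varpi$ extends holomorphically to $|a|\le\delta y$, where it is $O(y)$. Cauchy's inequality concludes the proof. ∎

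**Proposition 3.2.** *For $\beta\in\mathcal I_k$ we have $m(\beta)\le C\ell_k^{-\varepsilon/2}$ and $\chi(\beta)\ge c\,\ell_k^{1-\varepsilon}$.*

*Proof.* On the tube $g_k$ is close to $1$, so $m_k\asymp\ell_k^{-\varepsilon/2}$ by (2.6).

Let $\zeta$ be the field of Section 2.1 with $L=\infty$ and $g=g_k$. Integrating over it adds all the remaining scales of the interaction. Therefore
$$\ell_k\big(p(2h_k)-p(h_k)\big)=\lim_{n\to\infty}\frac1n\log\frac{\mathbb EF_k([0,n];2+\zeta)_{++}}{\mathbb EF_k([0,n];1+\zeta)_{++}} .$$
By (2.1), $|F_k([0,n];h)|\le C^ne^{\kappa\|h\|^2}$. So the numerator is at most $C^n$ by Lemma 2.1. By Jensen's inequality the denominator is at least $F_k([0,n];1)_{++}$, whose growth rate is $\varpi(1)>0$. Convexity of $p$ gives
$$m(\beta)\le\frac{p(2h_k)-p(h_k)}{h_k}\le Cm_k .$$

For the susceptibility, apply (F2) to the finite-range chain and then use (F1). Together with (3.1) and Lemma 3.1(a), this gives
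$$\tfrac12\le\varpi(1)-\varpi(0)\le\tfrac12\ell_kh_k^2\,\chi(\beta).$$
Hence $\chi(\beta)\ge m_k^2\ell_k$. ∎

For the opposite bounds we follow the orbits of the endpoints $\beta_k^\pm$ a little beyond the tube.

**Lemma 3.3.** *Fix a large constant $M_2$, and let $\varepsilon$ be small. For large $k$ and $\beta=\beta_k^\pm$, there is $k'$ with $k\le k'\le k+C(\varepsilon)$ such that, at step $k'$,*
$$\tfrac14M_2\varepsilon\le\pm x\le2M_2\varepsilon,\qquad\tfrac12M_2\varepsilon^{3/2}\le\mp(w-\varepsilon)\le2M_2\varepsilon^{3/2},\qquad\|S\|\le C\varepsilon^{3/2}.$$

*Proof.* At step $k$ we have $\pm u\ge M\varepsilon/2$ and $|v|\le CM_1\varepsilon$. As long as $|u|\le2M_2\varepsilon$ and $|w-\varepsilon|\le2M_2\varepsilon^{3/2}$, the equations (2.11) give
$$u'=(1+\tau\mu)u+O(\varepsilon^{3/2}),\qquad v'=(1-\tau\mu)v+O(\varepsilon^{3/2}).$$
For small $\varepsilon$, the constants here do not depend on $M$, $M_1$ or $M_2$. Thus $\pm u$ grows geometrically, while $|v|\le CM_1\varepsilon$ and $\|S\|\le C\varepsilon^{3/2}$ persist.

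Let $k'$ be the first step with $|u|\ge M_2\varepsilon$. There
$$w-\varepsilon=\sqrt\varepsilon\,\big(v-u/\sqrt2\big),\qquad x=u/2+v/\sqrt2+o(\varepsilon).$$
The claim follows for $M_2$ much larger than $M_1$. ∎

**Theorem 3.4.** *For $J_1$ large and then $\varepsilon>0$ small, $\beta_c=\beta_*$, and*
$$m(\beta)\asymp(\beta-\beta_c)^{\varepsilon\nu/2}\quad(\beta\downarrow\beta_c),\qquad\chi(\beta)\asymp(\beta_c-\beta)^{-(1-\varepsilon)\nu}\quad(\beta\uparrow\beta_c).$$

*Proof.* Let $\bar x$ be the value of $x$ at the step $k'$ of Lemma 3.3. From that step on, we use a modified iteration with $\bar g_j=e^{\bar x_j}$ and $\bar x_j=\pm\bar x$. As long as $w_j\le3\varepsilon$, (2.10) and (2.6) give
$$\begin{aligned}
\log(w_{j+1}/w_j)&=-2\tau\bar x_j+O(\varepsilon),\\
\|S_{j+1}\|&\le\tfrac34\|S_j\|+CM_2\varepsilon w_j,\\
\log(g_{j+1}/g_j)&=\tau(\varepsilon-w_j)+O(\varepsilon^{3/2}).
\end{aligned}\tag{3.2}$$
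The second line keeps $\|S_j\|\le C\varepsilon^{3/2}$. The constants in (3.2) do not depend on $M_2$.

*The magnetization at $\beta_k^+$.* Here $\bar x>0$, and we take $\bar x_j=\bar x$ for all $j\ge k'$. By (3.2) and Lemma 3.3, $w_j$ and $S_j$ tend to zero geometrically, and $g_j$ increases. So $\bar g_j\le g_j$, and the modified interaction is weaker than $J$. Also $\sum_{j\ge k'}|\log z_j|\le C(\varepsilon)$, so $m_j$ converges to a limit $m_\infty\asymp\ell_k^{-\varepsilon/2}$.

Consider the chain of Proposition 2.6 on $\{1,\dots,\ell_j\}$ with $\eta=\eta'=+$ and $h=0$. Its mean magnetization is
$$m_j\,\partial_a\log F_j([0,1];a)_{++}\big|_{a=0}=m_j\big(1+O(\|K^{(j)}\|)\big)\longrightarrow m_\infty .$$
Its boundary fields are nonnegative, and they tend to zero with the distance from the ends, uniformly in $j$. By (F1), the limit is at most $m(\beta_k^+)$. Therefore
$$m(\beta_k^+)\ge c(\varepsilon)\,\ell_k^{-\varepsilon/2}.\tag{3.3}$$

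*The susceptibility at $\beta_k^-$.* Here $\bar x<0$. We take $\bar x_j=\bar x$ if $w_j\le2\varepsilon$, and $\bar x_j=-\bar x$ otherwise. By (3.2), $w_j$ increases in the first case and decreases in the second. It therefore stays in $[\varepsilon+\frac12M_2\varepsilon^{3/2},3\varepsilon]$. Consequently $\log g_j$ decreases by at least $\varepsilon^{3/2}$ at each step. In particular $\bar g_j\ge g_j$, so now the modified interaction is stronger than the original one.

Stop at a step $j$. Let $J^a$ be the modified interaction accumulated so far, and let $J^b=\sum_{i\ge j}J^{(i)}$. Then $J\le J^a+J^b$. The chain $J^a$ has finite range, so its susceptibility is $p_j''(0)$. By (3.1), Lemma 3.1(b) and (2.6),
$$\chi^a\le C\varepsilon^{-1/2}m_j^2\ell_j,\qquad B=2\beta\sum_{n\ge1}J^b(n)\le C\ell_j^{\varepsilon-1}\le\frac{Cg_j}{m_j^2\ell_j}.$$
Thus $B\chi^a\le C\varepsilon^{-1/2}g_j$, which is at most $1/2$ for some $j\le k+C(\varepsilon)$. By (F1) and (F3), the free susceptibility at $\beta_k^-$ is at most $2\chi^a\le C(\varepsilon)\ell_k^{1-\varepsilon}$.

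*Conclusion.* Proposition 3.2 gives $m(\beta_*)=0$. By (3.3) and monotonicity, $m(\beta)>0$ for every $\beta>\beta_*$. Hence $\beta_c=\beta_*$. In particular the free and plus states coincide at $\beta_k^-$, and
$$\chi(\beta_k^-)\le C(\varepsilon)\,\ell_k^{1-\varepsilon}.\tag{3.4}$$
Both $m$ and $\chi$ are monotone on the relevant side of $\beta_c$. So (3.3), (3.4) and Proposition 3.2 give
$$m(\beta)\asymp L^{-k\varepsilon/2}\ \text{ on }[\beta_{k+1}^+,\beta_k^+],\qquad\chi(\beta)\asymp L^{k(1-\varepsilon)}\ \text{ on }[\beta_k^-,\beta_{k+1}^-].$$
On these intervals $|\beta-\beta_c|\asymp L^{-k/\nu}$ by Theorem 2.13. This finishes the proof. ∎

## 4 Concluding Remarks

We have shown that a contour expansion, carried out scale by scale, controls the critical point of the chain (1.1) for $\alpha$ close to $2$. It gives pure power laws for the magnetization and the susceptibility, with the exponents predicted by Kosterlitz.

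The hypothesis that $J_1$ is large enters only through Lemmas 2.10 and 2.12, which bring the chain into the tube. The fixed point and $\nu$ do not depend on $J_1$, and we expect the same exponents for $J_1=1$. Proving this would require showing, without a small parameter, that the critical inverse-square chain has a small activity in $\mathcal B$ at some large scale. The existence of the exponents in the rest of the range $3/2<\alpha<2$ also remains open.
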